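\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{fac}{Fact}[section]
\newtheorem{theo}[fac]{Theorem}
\newtheorem{prop}[fac]{Proposition}
\newtheorem{lem}[fac]{Lemma}
\newtheorem{sub}[fac]{Sublemma}
\newtheorem{coro}[fac]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[fac]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[fac]{Example}
\newtheorem{rem}[fac]{Remark}
\newtheorem{rems}[fac]{Remarks}
\newtheorem*{conv}{Conventions and notations}
\newtheorem*{org}{Organisation of the article}
\newtheorem*{qu}{Question}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\sep}{\mathrm{sep}}
\renewcommand{\labelenumi}{\rm\roman{enumi})}

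\title{On del Pezzo fibrations over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over an arbitrary finite field, every threefold fibred over the projective line into del Pezzo surfaces of degree at least three is unirational. The same holds for fibrations into cubic hypersurfaces and into intersections of two quadrics. The proof rests on a construction of rational functions that have, above a given finite set, only points of degree divisible by a given integer.
\end{abstract}

\maketitle

\section{Introduction}

A nonsingular cubic surface is unirational over its base field as soon as it has a rational point. This goes back to B.~Segre and Yu.\,I.~Manin, and is due to J.~Koll\'ar~\cite{Ko} in full generality. The same is true for del Pezzo surfaces of higher degree.

Now let $f\colon X \to \Pb^1_k$ be a morphism whose generic fibre $V$ is a del Pezzo surface of degree at least three. If $k$ is algebraically closed then $V$ has a point over $k(t)$, and so $X$ is unirational. If $k$ is finite then $f$ need not have a section. What one needs instead is a rational curve on $X$ that is defined over $k$ and dominates $\Pb^1$. In other words, one needs a substitution $t = \varphi(s)$, for a non-constant $\varphi \in k(s)$, after which $V$ has a point. Let us call the extensions $k(s)/k(t)$ arising in this way {\em rational}.

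\begin{qu}
Let $k$ be a finite field. Does every del Pezzo surface of degree at least three over $k(t)$ have a point over a rational extension? Is the total space of every fibration into such surfaces over $\Pb^1_k$ unirational over $k$?
\end{qu}

\begin{rem}
There may be obstructions at arbitrarily many places. For instance, let $a \in k^*$ be a non-cube and $P \in k[t]$ be separable. Then the cubic surface
$$x_0^3 - a x_1^3 = P(t)\,(x_2^3 - a x_3^3)$$
is locally insoluble at every prime factor of $P$ of degree prime to three. A rational extension has to remove all the local obstructions at once. The Hurwitz formula shows that, when there are many of them, this cannot be achieved by ramification alone.
\end{rem}

When $k$ is large in terms of the degree of a smooth projective model of $X$, rational curves are provided by the theorem of J.~Koll\'ar and E.~Szab\'o~\cite{KS}. For a fixed field $k$, this covers only a bounded family of fibrations. Whether separably rationally connected varieties over small finite fields carry enough rational curves is a well-known open problem, of which the question above is an instance.

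In dimension one lower, that is, for conic bundles, the corresponding question is due to V.\,I.~Yanchevski\u{\i}. E.~Boughattas~\cite{Bo} treated the case that all non-split fibres lie over rational points, and we refer to his article for earlier work of J.-F.~Mestre over large finite fields. The case of at most seven degenerate fibres was settled by J.~Koll\'ar and M.~Mella~\cite{KM}, in odd characteristic.

In this article, we answer the question above affirmatively. No assumption is made on the size of $k$, on its characteristic, or on the singular fibres.

\begin{theo}
\label{main}
Let $k$ be a finite field and $f\colon X \to \Pb^1_k$ a dominant morphism of $k$-varieties. Suppose that the generic fibre $V$ is
\begin{enumerate}
\item a del Pezzo surface of degree at least three, or
\item a smooth cubic hypersurface of dimension at least two, or
\item a smooth complete intersection of two quadrics of dimension at least two.
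\end{enumerate}
Then $V$ becomes unirational over a rational extension of $k(t)$. In particular, $X$ is unirational over $k$.
\end{theo}

The local obstructions are removed by enlarging residue fields. The following elementary result shows that this can be done at any finite number of places simultaneously, without leaving genus zero.

\begin{theo}
\label{fibres}
Let $k$ be a finite field, $S \subset \kb$ a finite set, and $n$ a positive integer. Then there exists a rational function $\varphi \in k(s)$, having a pole at infinity, such that $[k(x):k]$ is divisible by $n$ for every $x \in \varphi^{-1}(S)$.
\end{theo}

\begin{rems}
i) Our aim in proving Theorem~\ref{fibres} is to move each point of $S$ to a position $x$ such that the field extension needed there is obtained by extracting a root of $x$. Degenerate fibres whose splitting field is encoded in their position in this manner occur in the work of A.-S.~Elsenhans and J.~Jahnel~\cite[Section~3]{EJ}. Kummer substitutions were used to control factorisations over finite fields by C.~Hall~\cite{Ha} and P.~Pollack~\cite{Po}. Pollack moves the points by a translation, which requires $k$ to be large. We move them independently of each other, by means of a linearised polynomial in the sense of \O.~Ore~\cite{Or}.

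ii) In order to pass from local points to a global one, we rely on two deep results. One is Z.~Tian's local-global principle for zero-cycles~\cite{Ti}. The other is the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, proven in a recent preprint of V.~Alexeev and S.~Schreieder~\cite{AS}. The latter is needed only for cubics.
\end{rems}

As an application, we show that conic bundles over $\Pb^2$ with a discriminant curve of degree at most seven are unirational over every finite field of odd characteristic. A further application concerns the density of rational curves on fibrations over a base of arbitrary dimension.

\begin{org}
Section~\ref{zwei} states the results from the literature that we use. Theorem~\ref{fibres} is proven in Section~\ref{drei}, the essential step being Proposition~\ref{move}. In Section~\ref{vier}, we remove the local obstructions and the Brauer--Manin obstruction, for an arbitrary geometrically rational surface. Theorem~\ref{main} is deduced in Section~\ref{fuenf}. The applications are given in Sections~\ref{sechs} and~\ref{sieben}.
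\end{org}

\begin{rems}
i) Theorem~\ref{fibres} does not hold for all finite subsets of $\Pb^1(\kb)$, since $\varphi$ maps $\Pb^1(k)$ to itself. This is why one place of degree one requires a separate treatment, which is given in Lemma~\ref{oneplace}.

ii) We do not settle the analogous question for del Pezzo surfaces of degrees two and one. For these, we obtain only Theorem~\ref{obstr}.
\end{rems}

\begin{conv}
i) Throughout, $k = \bbF_{\!q}$ is a finite field of characteristic $p$, and $k_n \subset \kb$ is its extension of degree $n$. Varieties are integral and del Pezzo surfaces are smooth.

ii) For $x \in \kb$, we put $\deg x := [k(x):k]$. If $x \neq 0$ then $\ord x$ denotes its multiplicative order. A subset of $\kb$ is called {\em stable} if it is finite and invariant under $\Gal(\kb/k)$.

iii) A field is called a {\em rational function field} if it is $k$-isomorphic to $k(t)$. Note that a rational extension of a rational extension is rational. The perfect closure of $k(t)$ is the union of the rational extensions $k(t^{1/p^i})$.
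\end{conv}

\section{Generalities on rational surfaces over function fields}
\label{zwei}

None of the results in this section is new.

\begin{fac}[Unirationality]
\label{unirat}
Let $V$ be a variety of one of the three types in Theorem~\ref{main}, over an arbitrary field $F$. If $V(F) \neq \emptyset$ then $V$ is unirational over $F$.
\end{fac}

This is \cite[Theorem~1]{Ko} for cubic hypersurfaces and is shown in \cite[Section~4]{BW} for intersections of two quadrics. These two cases include the del Pezzo surfaces of degrees three and four. For degree at least five, see \cite[Theorem~2.1]{Va}.

\begin{fac}[Criteria for the existence of a point]
\label{points}
Let $V$ be a del Pezzo surface of degree $d$ over a field $F$. Each of the following conditions implies that $V(F) \neq \emptyset$.
\begin{enumerate}
\item $d \geq 5$, the field $F$ is global, and $V$ has a point over every completion of $F$ \cite[Theorem~2.1]{Va}.
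\item $d = 4$, the characteristic is not $2$, and $V$ has a zero-cycle of odd degree \cite{Br}.
\item $d = 4$ and $F$ is perfect of characteristic $2$ \cite{DD}.
\item $d = 3$ and $V$ has a zero-cycle of degree prime to three \cite{AS}.
\end{enumerate}
\end{fac}

For the remainder of this section, $V$ is a smooth, projective, geometrically rational surface over $K = k(t)$.

\begin{fac}[Constant field extensions and completions]
\label{const}
There is some $n$ such that $V(k_n(t)) \neq \emptyset$. Moreover, $V(K_v) \neq \emptyset$ for all but finitely many places $v$ of $K$.
\end{fac}

Indeed, $V$ has a point over $\kb(t)$, for example by~\cite{dJS}. The second assertion follows from the Lang--Weil estimates and Hensel's lemma.

\begin{fac}[Models]
\label{model}
There are a smooth projective threefold $Y$ over $k$ and a morphism $g\colon Y \to \Pb^1_k$ with generic fibre $V$. The fibre of $g$ over any $k$-rational point contains a $k$-rational point.
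\end{fac}

The first assertion is resolution of singularities in dimension three~\cite{CP}. The second one holds since the number of $k$-rational points on the fibre is congruent to $1$ modulo $q$, by \cite[Corollary~1.2]{FR} or \cite[Theorem~1.1]{Es}.

\begin{fac}[The Brauer group]
\label{brauer}
The group $\Pic V_{K^\sep}$ is free of finite rank. There is an exact sequence
$$\Br K \longrightarrow \Br V \longrightarrow H^1(K, \Pic V_{K^\sep}) \longrightarrow 0 \, ,$$
which is compatible with restriction to finite separable extensions of $K$.
\end{fac}

In fact, $V$ is rational over $K^\sep$ by~\cite{Co}, so that $\Br V_{K^\sep} = 0$. The sequence then results from the Hochschild--Serre spectral sequence, as $H^3(K, \mathbb{G}_m) = 0$ for a global field.

We write $V(\bbA_K)^{\Br}$ for the set of all $(x_v) \in \prod_v V(K_v)$ such that $\sum_v \inv_v \beta(x_v) = 0$ for every $\beta \in \Br V$.

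\begin{fac}[Z.~Tian \cite{Ti}]
\label{tian}
Suppose that $V(\bbA_K)^{\Br} \neq \emptyset$. Then, for every prime $\ell \neq p$, the surface $V$ has a zero-cycle of degree prime to $\ell$.
\end{fac}

\section{Rational extensions with prescribed behaviour I--\\The construction}
\label{drei}

Let us call a function $\varphi \in k(s)$ {\em admissible} if it has a pole at infinity. A composition of admissible functions is admissible. If $\varphi$ is admissible and $S$ is stable then $\varphi^{-1}(S)$ is again a stable subset of $\kb$. We shall repeatedly use that
\begin{equation}
\label{inherit}
\deg \varphi(x) \mid \deg x \qquad \text{for every } x \in \varphi^{-1}(S) \, .
\end{equation}
Thus, a divisibility of the degrees that has once been achieved survives all further substitutions. This allows us to treat one prime at a time.

\begin{lem}
\label{ppart}
Let $S$ be stable and $e \geq 1$. Then there is an admissible $\varphi$ such that $p^e \mid \deg x$ for every $x \in \varphi^{-1}(S)$.
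\end{lem}

\begin{proof}
Replacing $S$ by its preimage under $s + 1/s$, we may assume that $0 \notin S$. Choose a multiple $N$ of $p^{e-1}$ such that $S \subset k_N$, and put $Q := q^N$ and $\varphi := s^Q - s$.

If $\varphi(x) = \alpha \in S$ then $x^{Q^i} = x + i\alpha$ for every $i \geq 0$. Hence, $\deg x$ divides $pN$, but not $N$. It is therefore divisible by the full power of $p$ occurring in $pN$.
\end{proof}

From now on, let $\ell \neq p$ be a prime number and $\mu_\ell \subset \kb$ be the group of the $\ell$-th roots of unity.

\begin{defi}
A stable set $S$ is {\em $\ell$-separated} if, for every $\alpha \in S$, one has
\begin{enumerate}
\item $\mu_\ell \subset k(\alpha)$, and
\item $\zeta\alpha \notin S$ for every $\zeta \in \mu_\ell \setminus \{1\}$.
\end{enumerate}
Note that the second condition implies $0 \notin S$.
\end{defi}

\begin{lem}
\label{separate}
Let $S$ be a stable set such that $\mu_\ell \subset k(\alpha)$ for every $\alpha \in S$. Then there is an admissible $\varphi$ such that $\varphi^{-1}(S)$ is $\ell$-separated.
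\end{lem}

\begin{proof}
Consider the finite set
$$R := \Big\{ \frac{\alpha' - \alpha}{\zeta - 1} \;\Big|\; \alpha, \alpha' \in S,\ \zeta \in \mu_\ell \setminus \{1\} \Big\} \, .$$
Choose a non-zero $D \in k[T]$ that vanishes at $x^\ell$ for every $x \in R$, and put
$$\varphi := s + \frac1{D(s^\ell)} \, .$$
This function is admissible and has a pole at each element of $R$. Condition~i) is inherited from $S$. Suppose that $x$ and $\zeta x$ both belong to $\varphi^{-1}(S)$, for some $\zeta \in \mu_\ell \setminus \{1\}$. Then $\varphi(\zeta x) - \varphi(x) = (\zeta - 1)x$ shows that $x \in R$. Hence $\varphi(x) = \infty$, a contradiction.
\end{proof}

\begin{sub}
\label{interpol}
Let $C_1 \subseteq C \subset \kb^*$ be stable sets such that $\mu_\ell \subset k(c)$ for every $c \in C_1$, and let $e \geq 1$. Then there is a monic polynomial $L \in k[T]$ such that
\begin{enumerate}
\item $L(c) = 1$ for $c \in C \setminus C_1$,
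\item $L(c) \in \mu_\ell \setminus \{1\}$ for $c \in C_1$, and
\item every root of $L$ is non-zero and of multiplicative order divisible by $\ell^e$.
\end{enumerate}
\end{sub}

\begin{proof}
Put $k' := k(\mu_\ell)$, $r := [k':k]$, and $q' := q^r$. Write $\sigma$ for the automorphism $x \mapsto x^q$ of $\kb$, and fix some $\zeta \in \mu_\ell \setminus \{1\}$. By assumption, each $\Gal(\kb/k)$-orbit in $C_1$ splits into exactly $r$ orbits under $\Gal(\kb/k')$, which are cyclically permuted by $\sigma$. Select one of these in each case, and let $C_0 \subseteq C_1$ be the union of the orbits selected.

We ask for a polynomial $L_0 \in k'[T]$ such that
$$L_0(c) = \zeta \;\text{ for } c \in C_0 \cup \{0\} \qquad \text{and} \qquad L_0(c) = 1 \;\text{ for } c \in C \setminus C_0 \, .$$
By the Chinese remainder theorem, these conditions define an invertible residue class in $k'[T]$ modulo $T \prod_{c \in C} (T-c)$. According to Dirichlet's theorem for polynomial rings \cite[Theorem~4.8]{Ro}, this class contains monic irreducible polynomials of every sufficiently large degree. Let $L_0$ be one of them, of a degree $b$ that is divisible by $2\ell^e$. Put
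$$L := \prod_{i=0}^{r-1} \sigma^i(L_0) \in k[T] \, .$$
Then $L(c) = \prod_{i=0}^{r-1} \sigma^i\big(L_0(\sigma^{-i}c)\big)$. For $c \in C \setminus C_1$, all factors are equal to $1$. For $c \in C_1$, exactly one of the elements $\sigma^{-i}c$ lies in $C_0$, so that $L(c)$ is a conjugate of $\zeta$. This shows i) and~ii).

Finally, every root of $L$ is conjugate to a root $\theta$ of $L_0$. As $b$ is even, the norm of $\theta$ down to $k'$ is $L_0(0)$. I.e.,
$$\theta^E = \zeta \qquad \text{for } E := \frac{q'^{\,b} - 1}{q' - 1} \, .$$
Since $q' \equiv 1 \pmod \ell$ and $\ell^e \mid b$, one has $\ell^e \mid E$. Consequently, $\ell^{e+1} \mid \ord \theta$.
\end{proof}

\begin{prop}[Moving the points]
\label{move}
Let $S$ be $\ell$-separated and $e \geq 1$. Then there is a non-constant polynomial $\psi \in k[s]$ such that every $x \in \psi^{-1}(S)$ is non-zero and satisfies
$$\ell \mid \ord x \qquad \text{or} \qquad \ell^e \mid \deg x \, .$$
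\end{prop}

\begin{proof}
{\em First step.} The polynomial.

\noindent
We may assume that $S \neq \emptyset$. Choose a power $Q$ of $q$ such that $S \subset \bbF_{\!Q}^*$, and write $Q - 1 = \ell^a m$, with $m$ prime to $\ell$. As $\mu_\ell \subset \bbF_{\!Q}$, one has $a \geq 1$. Put
$$C := \{\alpha^{\ell^a} \mid \alpha \in S\} \qquad \text{and} \qquad C_1 := \{\alpha^{\ell^a} \mid \alpha \in S,\ \ell \nmid \ord \alpha\} \, .$$
Then $c^m = 1$ for every $c \in C$. Moreover, if $\ell \nmid \ord\alpha$ then $\alpha$ is a power of $\alpha^{\ell^a}$. Hence, $\mu_\ell \subset k(c)$ for every $c \in C_1$. Let $L = \sum_i l_i T^i$ be a polynomial as in Sublemma~\ref{interpol}, and define
$$\psi := \Big( \sum_i l_i s^{Q^i} \Big)^{\!m} \in k[s] \, .$$
In terms of the $\bbF_{\!Q}$-linear operator $\Phi\colon \kb \to \kb$, $x \mapsto x^Q$, this means $\psi(x) = (L(\Phi)x)^m$.\smallskip

\noindent
{\em Second step.} The fibres.

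\noindent
Suppose that $\psi(x) = \alpha \in S$. Then $x \neq 0$, because $\psi(0) = 0$. Put
$$z := L(\Phi)x \, , \qquad c := \alpha^{\ell^a} \in C \, , \qquad \text{and} \qquad \lambda := L(c) \in \mu_\ell \, .$$
From $z^m = \alpha$, we find $z^{Q-1} = c$. In other words, $z$ is an eigenvector of $\Phi$ for the eigenvalue $c \in \bbF_{\!Q}$. As $\lambda \in \bbF_{\!Q}$, too, it follows that $L(\Phi)(z/\lambda) = z$. Therefore,
\begin{equation}
\label{decomp}
x = \frac{z}\lambda + v \, , \qquad \text{where } L(\Phi)v = 0 \, .
\end{equation}

\noindent
{\em Third step.} The case that $v = 0$.

\noindent
We claim that $\ell \mid \ord x$. Otherwise, $\alpha' := x^m = \alpha\lambda^{-m}$ is of order prime to $\ell$ and satisfies $\alpha'^{\,\ell^a} = c$. These two properties determine $\alpha'$ uniquely.

If $c \notin C_1$ then $\lambda = 1$. Hence, $\alpha = \alpha'$ is of order prime to $\ell$, which means that $c \in C_1$, a contradiction. If $c \in C_1$ then the uniqueness shows that $\alpha' \in S$. But $\alpha = \lambda^m \alpha'$, and $\lambda^m \in \mu_\ell \setminus \{1\}$. This is impossible, since $S$ is $\ell$-separated.\smallskip

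\noindent
{\em Fourth step.} The case that $v \neq 0$.

\noindent
Put $d := \deg x$. Then $\Phi^d$ fixes $x$. Furthermore, $\Phi^m$ fixes $z/\lambda$, because $c^m = 1$. By~(\ref{decomp}), the non-zero element $v$ is thus annihilated by both $\Phi^{dm} - 1$ and $L(\Phi)$. Hence, the polynomials $T^{dm} - 1$ and $L$ are not coprime in $k[T]$. A common root has an order that divides $dm$ and, by Sublemma~\ref{interpol}.iii), is divisible by $\ell^e$. As $\ell \nmid m$, this yields $\ell^e \mid d$.
\end{proof}

\begin{coro}
\label{lpart}
Let $S$ be $\ell$-separated and $e \geq 1$. Then there is an admissible $\varphi$ such that $\ell^e \mid \deg y$ for every $y \in \varphi^{-1}(S)$.
\end{coro}

\begin{proof}
The order of $q$ modulo $\ell^{j+1}$ divides $(\ell-1)\ell^j$ and tends to infinity with $j$. We may therefore choose $j$ such that this order is divisible by $\ell^e$. Put $\varphi := \psi(s^{\ell^j})$, for $\psi$ as in Proposition~\ref{move}.

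Let $y \in \varphi^{-1}(S)$ and $x := y^{\ell^j}$. If $\ell^e \mid \deg x$ then $\ell^e \mid \deg y$. Otherwise, $\ell \mid \ord x$, and hence $\ell^{j+1} \mid \ord y$. This shows $q^{\deg y} \equiv 1 \pmod{\ell^{j+1}}$, which again implies $\ell^e \mid \deg y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibres}]
We may enlarge $S$ so that it is stable. We argue by induction on $n$, for all stable sets at once, the case $n = 1$ being trivial.

If $n$ is the product of two coprime integers greater than $1$ then we apply the induction hypothesis twice and use~(\ref{inherit}). If $n$ is a power of $p$ then Lemma~\ref{ppart} applies.

There remains the case that $n = \ell^e$, for a prime $\ell \neq p$. As $\ell - 1 < n$, a first substitution makes all degrees divisible by $\ell - 1$. Then each point generates a field containing $\mu_\ell$. By Lemma~\ref{separate}, a second substitution leads to an $\ell$-separated set. Corollary~\ref{lpart} provides a third one, and the composition of the three is as required.
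\end{proof}

\begin{ex}
Let $k = \bbF_{\!5}$, $\ell = 2$, $e = 1$, and $S = \{1, 2\}$. One may take $Q = 5$, so that $m = 1$ and $C = C_1 = \{1\}$. The polynomial $L = T - 2$ has the properties listed in Sublemma~\ref{interpol}. It leads to $\psi = s^5 - 2s$ and $\varphi = s^{20} - 2s^4$. Indeed, for $\alpha \in S$, all irreducible factors of
$$\varphi - \alpha = (s^4 + \alpha)\big((s^4 + \alpha)^4 - 2\big)$$
are of even degree.
\end{ex}

\section{Rational extensions with prescribed behaviour II--\\The obstructions}
\label{vier}

In this section, $V$ is a smooth, projective, geometrically rational surface over $K = k(t)$.

\begin{lem}
\label{oneplace}
There are a rational extension $K'/K$ and a place $w$ of $K'$ with residue field $k$ such that $V(K'_w) \neq \emptyset$.
\end{lem}

\begin{proof}
Let $g\colon Y \to \Pb^1_k$ be a model as in Fact~\ref{model} and $y \in Y(k)$ a point above $t = 0$. The completed local ring of $Y$ at $y$ is isomorphic to $k[[u_1, u_2, u_3]]$. In this ring, $t$ is a non-zero power series without constant term. Let $(a_1, a_2, a_3)$ be the lexicographically smallest exponent occurring in it, choose $N > a_1 + a_2 + a_3$, and substitute
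$$(u_1, u_2, u_3) := (s^{N^2}, s^N, s) \, .$$
The monomial chosen then has strictly smaller order in $s$ than all the others. We thus obtain a point $\xi \in Y(k((s)))$ such that $\tau := g(\xi)$ is a non-zero element of $s\,k[[s]]$.

As $\tau$ is transcendental over $k$, the point $\xi$ lies on the generic fibre. Hence, $g$ is smooth at $\xi$. By the implicit function theorem over $k((s))$, the set $g\big(Y(k((s)))\big)$ contains a neighbourhood of $\tau$. In particular, it contains a non-constant polynomial $\varphi \in k[s]$. A point of $Y(k((s)))$ above $\varphi$ is nothing but a point of $V$ over $k((s))$, where $K$ is embedded via $t \mapsto \varphi(s)$. We may therefore take $K' := k(s)$ and, for $w$, the place $s = 0$.
\end{proof}

\begin{prop}[The local obstructions]
\label{local}
There is a rational extension $K'/K$ such that $V(K'_w) \neq \emptyset$ for every place $w$ of $K'$.
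\end{prop}

\begin{proof}
By Lemma~\ref{oneplace} and a change of the coordinate, we may assume that $V$ has a point over the completion of $K$ at infinity. According to Fact~\ref{const}, the places at which $V$ has no local point then correspond to a stable set $S \subset \kb$. Moreover, $V(k_n(t)) \neq \emptyset$ for some $n$. Let $K' = k(s)$ be given by $t = \varphi(s)$, for $\varphi$ as in Theorem~\ref{fibres}.

Let $w$ be a place of $K'$ and $v$ the place of $K$ below it. If $V(K_v) \neq \emptyset$ then there is nothing to show. Otherwise, $w$ corresponds to a point of $\varphi^{-1}(S)$. Hence, the residue field of $w$ contains $k_n$, and so does $K'_w$ itself. Consequently, $K'_w$ contains $k_n(t)$, and $V(K'_w) \neq \emptyset$.
\end{proof}

\begin{sub}
\label{primitive}
For every $D \geq 2$, the extension $k(s)/k(t)$ given by $t = s^{D-1} + 1/s$ is separable of degree $D$ and has no proper intermediate fields.
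\end{sub}

\begin{proof}
There are exactly two places above $t = \infty$. Both are of degree one, and their ramification indices are $D-1$ and $1$. This shows that the extension is separable of degree $D$.

Let $M$ be an intermediate field. If the two places have the same restriction to $M$ then this is the only place of $M$ above infinity, so that $[M:k(t)]$ divides both ramification indices. Otherwise, both places are totally ramified over $M$, and $[k(s):M]$ divides both indices. Hence, $M = k(t)$ or $M = k(s)$.
\end{proof}

\begin{theo}
\label{obstr}
Let $V$ be a smooth, projective, geometrically rational surface over $K = k(t)$, for $k$ a finite field of characteristic $p$. Then there is a rational extension $K'/K$ such that $V_{K'}(\bbA_{K'})^{\Br} \neq \emptyset$. In particular, $V_{K'}$ has a zero-cycle whose degree is a power of $p$.
\end{theo}

\begin{proof}
By Proposition~\ref{local}, we may assume that there is a family $(x_v) \in \prod_v V(K_v)$. The Galois operation on $P := \Pic V_{K^\sep}$ factors via the group $G$ of a finite Galois extension $M/K$. Put $D := 2 \cdot \#G$ and let $K' \subset K^\sep$ be the extension of degree $D$ from Sublemma~\ref{primitive}.

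For reasons of degree, $K'$ is not contained in $M$. Hence, $K' \cap M = K$ and $\Gal(MK'/K') = G$. As $P$ is torsion-free, both $H^1(K, P)$ and $H^1(K', P)$ are identified with $H^1(G, P)$ via inflation. Thus, the restriction $H^1(K, P) \to H^1(K', P)$ is an isomorphism, and both groups are annihilated by $D$. By Fact~\ref{brauer}, this has two consequences.
\begin{enumerate}
\item The group $\Br V_{K'}$ is generated by the images of $\Br V$ and $\Br K'$.
\item For every $\beta \in \Br V$, the class $D\beta$ comes from $\Br K$.
\end{enumerate}

For a place $w$ of $K'$ above $v$, let $x_w \in V(K'_w)$ be the point induced by $x_v$. Then, for $\beta \in \Br V$,
$$\sum_w \inv_w \beta(x_w) = \sum_v \sum_{w \mid v} [K'_w : K_v] \inv_v \beta(x_v) = \sum_v \inv_v (D\beta)(x_v) = 0 \, ,$$
by ii) and the reciprocity law. The classes from $\Br K'$ impose no condition, again by the reciprocity law. Hence, i) shows that $(x_w) \in V_{K'}(\bbA_{K'})^{\Br}$. The final assertion follows from Fact~\ref{tian}.
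\end{proof}

\section{Rational points}
\label{fuenf}

Theorem~\ref{obstr} gives no information at the prime $p$. For cubic surfaces, the following observation makes up for this.

\begin{lem}
\label{three}
Every cubic surface over a perfect field $F$ of characteristic $3$ has an $F$-rational point.
\end{lem}

\begin{proof}
Write the equation as $a x_0^3 + f_1 x_0^2 + f_2 x_0 + f_3 = 0$, where $f_i$ is a form of degree $i$ in $x_1$, $x_2$, and $x_3$. The forms $f_1$ and $f_2$ have a common non-trivial zero $y$ over an extension $F'/F$ of degree at most two. On the line consisting of the points $(x_0 : \lambda y)$, the equation reads $a x_0^3 + f_3(y)\lambda^3 = 0$. As $F'$ is perfect, the surface has an $F'$-rational point.

If this point is not $F$-rational then the line joining it with its conjugate is defined over $F$. This line is either contained in the surface or meets it residually in an $F$-rational point.
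\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
{\em First step.} Del Pezzo surfaces.

\noindent
Let $V$ be a del Pezzo surface of degree $d \geq 3$ over $K = k(t)$. We show that $V$ has a point over a rational extension.

If $(d, p) = (3, 3)$ or $(4, 2)$ then $V$ has a point over the perfect closure of $K$, by Lemma~\ref{three} or Fact~\ref{points}.iii), respectively. This point is defined over $k(t^{1/p^i})$ for some $i$.

In all other cases, take $K'$ as in Theorem~\ref{obstr}. For $d \geq 5$, Fact~\ref{points}.i) shows that $V(K') \neq \emptyset$. For $d = 4$, we have $p \neq 2$, so that $V_{K'}$ has a zero-cycle of odd degree and Fact~\ref{points}.ii) applies. For $d = 3$, we have $p \neq 3$, so that $V_{K'}$ has a zero-cycle of degree prime to three and Fact~\ref{points}.iv) applies.\smallskip

\noindent
{\em Second step.} Higher dimensions.

\noindent
Let $V$ be of type ii) or iii). As $K$ is infinite, Bertini's theorem provides a linear section of $V$, defined over $K$, that is a smooth surface. This is a del Pezzo surface of degree three or four. By the first step, $V$ has a point over a rational extension.\smallskip

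\noindent
{\em Third step.} Conclusion.

\noindent
Let $K' = k(s)$ be a rational extension such that $V(K') \neq \emptyset$. By Fact~\ref{unirat}, $V_{K'}$ is unirational over $K'$. Hence, there are inclusions
$$k(X) = K(V) \subseteq K'(V) \subseteq K'(y_1, \ldots, y_r) = k(s, y_1, \ldots, y_r) \, ,$$
for indeterminates $y_1, \ldots, y_r$. This means that $X$ is unirational over $k$.
\end{proof}

\begin{coro}
Let $k$ be a finite field, $n \geq 3$, and $d \geq 0$ be arbitrary. Then every integral hypersurface of bidegree $(d, 3)$ in $\Pb^1_k \times \Pb^n_k$ that has at least one smooth geometric fibre over $\Pb^1$ is unirational over $k$. \qed
\end{coro}

\section{An application: Conic bundles over the plane}
\label{sechs}

\begin{lem}
\label{conic}
Every smooth conic $C$ over $k(t)$ has a point over a rational extension.
\end{lem}

\begin{proof}
Apply Proposition~\ref{local} to the surface $C \times \Pb^1$ and use the Hasse principle for conics.
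\end{proof}

This is the case of conic bundle surfaces, asked for by Yanchevski\u{\i}. It combines with the following result of Koll\'ar and Mella \cite[Corollary~8]{KM}. Over a field of characteristic not $2$, a smooth conic bundle surface over $\Pb^1$ with at most seven degenerate geometric fibres is unirational as soon as it has a rational point.

\begin{theo}
Let $k$ be a finite field of odd characteristic and $X \to \Pb^2_k$ a conic bundle that is smooth outside a plane curve of degree at most seven. Then $X$ is unirational over $k$.
\end{theo}

\begin{proof}
Restrict $X$ to the generic member of a pencil of lines defined over $k$. This yields a conic bundle $V \to \Pb^1_K$, for $K = k(t)$, such that $K(V) = k(X)$. It has at most seven degenerate geometric fibres. As $K$ is infinite, there is a smooth fibre over a $K$-rational point. By Lemma~\ref{conic}, this fibre has a point over a rational extension $K'$.

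Let $F$ be the perfect closure of $K'$. A relatively minimal regular model of $V_F$ is smooth, has at most seven degenerate geometric fibres, and has an $F$-rational point. It is therefore unirational over $F$. A parametrisation is defined over a finite purely inseparable extension of $K'$, and this is a rational function field. One concludes as in the third step of the proof of Theorem~\ref{main}.
\end{proof}

\section{Another application: Density of rational curves}
\label{sieben}

Let us say that a $k$-variety $X$ has {\em dense rational curves} if $U(k(t)) \neq \emptyset$ for every non-empty open subset $U \subseteq X$. As $X(k)$ is finite, this means, for $\dim X > 0$, that the images of the non-constant rational maps $\Pb^1_k \dashrightarrow X$ are Zariski dense. Projective space has this property, as the curves $t \mapsto (1 : t : t^N : t^{N^2} : \ldots)$ show for large $N$. Hence, so does every variety that is unirational over $k$.

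\begin{theo}
\label{dense}
Let $k$ be a finite field and $X \to B$ a dominant morphism of $k$-varieties, whose generic fibre is of one of the three types in Theorem~\ref{main}. If $B$ has dense rational curves then so does $X$.
\end{theo}

\begin{proof}
Let $U \subseteq X$ be open and non-empty. After shrinking $B$, we may assume that $X \to B$ is smooth and projective, that all its fibres are of the same type as the generic one, and that they all meet $U$. Choose a point $b \in B(k(t))$. By Theorem~\ref{main}, the fibre $X_b$ becomes unirational over a rational extension $k(s)$. As this field is infinite, the non-empty open subset $U_b$ has a point over it. Hence, $U(k(s)) \neq \emptyset$, and $k(s)$ is $k$-isomorphic to $k(t)$.
\end{proof}

\begin{rem}
Theorem~\ref{dense} may be iterated. Thus, over every finite field, rational curves are dense on every tower of such fibrations over a unirational base. This includes all cubic surface bundles over $\Pb^m_k$ with smooth generic fibre, whatever $m$ and the discriminant may be.
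\end{rem}

\frenchspacing
\begin{thebibliography}{dJS}

\bibitem[AS]{AS}
Alexeev, V. and Schreieder, S.: Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, {\em Preprint}, arXiv:2609.15930

\bibitem[BW]{BW}
Benoist, O. and Wittenberg, O.: Intermediate Jacobians and rationality over arbitrary fields, {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 56} (2023), 1029--1084

\bibitem[Bo]{Bo}
Boughattas, E.: Unirationality and $R$-equivalence for conic bundles over quasi-finite fields, {\em Preprint}, 2024

\bibitem[Br]{Br}
Brumer, A.: Remarques sur les couples de formes quadratiques, {\em C. R. Acad. Sci. Paris S\'er. A} {\bf 286} (1978), 679--681

\bibitem[Co]{Co}
Coombes, K.\,R.: Every rational surface is separably split, {\em Comment. Math. Helv.} {\bf 63} (1988), 305--311

\bibitem[CP]{CP}
Cossart, V. and Piltant, O.: Resolution of singularities of threefolds in positive characteristic I, II, {\em J. Algebra} {\bf 320} (2008), 1051--1082, and {\bf 321} (2009), 1836--1976

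\bibitem[DD]{DD}
Dolgachev, I. and Duncan, A.: Regular pairs of quadratic forms on odd-dimensional spaces in characteristic 2, {\em Algebra Number Theory} {\bf 12} (2018), 99--130

\bibitem[EJ]{EJ}
Elsenhans, A.-S. and Jahnel, J.: On plane quartics with a Galois invariant Steiner hexad, {\em Int. J. Number Theory} {\bf 15} (2019), 1075--1109

\bibitem[Es]{Es}
Esnault, H.: Deligne's integrality theorem in unequal characteristic and rational points over finite fields, {\em Ann. of Math.} {\bf 164} (2006), 715--730

\bibitem[FR]{FR}
Fakhruddin, N. and Rajan, C.\,S.: Congruences for rational points on varieties over finite fields, {\em Math. Ann.} {\bf 333} (2005), 797--809

\bibitem[Ha]{Ha}
Hall, C.: $L$-functions of twisted Legendre curves, {\em J. Number Theory} {\bf 119} (2006), 128--147

\bibitem[dJS]{dJS}
de Jong, A.\,J. and Starr, J.: Every rationally connected variety over the function field of a curve has a rational point, {\em Amer. J. Math.} {\bf 125} (2003), 567--580

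\bibitem[Ko]{Ko}
Koll\'ar, J.: Unirationality of cubic hypersurfaces, {\em J. Inst. Math. Jussieu} {\bf 1} (2002), 467--476

\bibitem[KM]{KM}
Koll\'ar, J. and Mella, M.: Quadratic families of elliptic curves and unirationality of degree 1 conic bundles, {\em Amer. J. Math.} {\bf 139} (2017), 915--936

\bibitem[KS]{KS}
Koll\'ar, J. and Szab\'o, E.: Rationally connected varieties over finite fields, {\em Duke Math. J.} {\bf 120} (2003), 251--267

\bibitem[Or]{Or}
Ore, \O.: On a special class of polynomials, {\em Trans. Amer. Math. Soc.} {\bf 35} (1933), 559--584

\bibitem[Po]{Po}
Pollack, P.: An explicit approach to Hypothesis H for polynomials over a finite field, in: Anatomy of integers, CRM Proc. Lecture Notes 46, {\em Amer. Math. Soc.}, Providence 2008, 259--273

\bibitem[Ro]{Ro}
Rosen, M.: Number theory in function fields, Graduate Texts in Mathematics 210, {\em Springer}, New York 2002

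\bibitem[Ti]{Ti}
Tian, Z.: Local-global principle and integral Tate conjecture for certain varieties, {\em J. Amer. Math. Soc.} {\bf 38} (2025)

\bibitem[Va]{Va}
V\'arilly-Alvarado, A.: Arithmetic of del Pezzo surfaces, in: Birational geometry, rational curves, and arithmetic, {\em Springer}, New York 2013, 293--319

\end{thebibliography}
\end{document}
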